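\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bn}{\mathbf n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fN}{\mathfrak N}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Endpoint maximal estimates for curves]
{Endpoint maximal estimates for averages\\ over nondegenerate curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

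\begin{abstract}
Let $M$ be the maximal operator over the dilates of a smooth nondegenerate curve in $\R^d$, $d\ge3$. We show that $M$ maps $L^{d,1}$ to $L^{d,\infty}$ and that neither Lorentz index can be improved. We also find all pairs $(p,q)$, boundary cases included, for which the local maximal operator is bounded from $L^p$ to $L^q$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge 3$ and let $\gamma:[-1,1]\to\R^d$ be a smooth curve which is nondegenerate, that is,
\begin{equation}\label{nonv}
\det(\gamma'(s),\dots,\gamma^{(d)}(s))\neq0
\end{equation}
for all $s$. Given a nontrivial, nonnegative, continuous function $\psi$ supported in $(-1,1)$, we set
\[
Af(x,t)=\int f(x-t\gamma(s))\psi(s)\,ds,\quad t>0.
\]
The subject of this paper is the endpoint behavior of the maximal operators
\[
Mf(x)=\sup_{t>0}|Af(x,t)|,\qquad \overline Mf(x)=\sup_{1\le t\le2}|Af(x,t)|.
\]

The model for such problems is the spherical maximal function, which is bounded on $L^p(\R^d)$ exactly for $p>d/(d-1)$ by the theorems of Stein \cite{St} and Bourgain \cite{B2}. At the critical exponent it is of restricted weak type when $d\ge3$ \cite{B1}, but not when $d=2$ \cite{STW}. The $L^p$--$L^q$ bounds for its local version were found by Schlag \cite{Sch} and Schlag and Sogge \cite{SS}. The borderline cases were treated by Lee \cite{L} and, recently, by Lee and Zhao \cite{LZ}.

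For curves in $\R^3$, the first $L^p$ bounds on $M$ are due to Pramanik and Seeger \cite{PS}. The optimal range $p>3$ was obtained by Ko, Lee, and Oh \cite{KLO} and, independently, by Beltran, Guo, Hickman, and Seeger \cite{BGHS}. In higher dimensions boundedness was shown for $p>2d-2$ in \cite{KLO2}. Gan, Maldague, and Oh \cite{GMO} reached $p>2d-4$ for $d\ge4$, which is the limit of the local smoothing method \cite{BH}. After a further improvement in \cite{OW}, Gan, Oh, and Shin \cite{GOS} proved that $M$ is bounded on $L^p$ for all $p>d$. As for $\overline M$, Beltran, Duncan, and Hickman \cite{BDH} determined the $L^p$--$L^q$ range when $d=3$, apart from two edges and their common vertex. To our knowledge, the restricted weak type estimate at $p=d$ has been open for every $d\ge3$, and even the interior of the off-diagonal range has been open for $d\ge4$.

We settle both problems in all dimensions $d\ge 3$.

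\begin{thm}\label{max}
Let $d\ge3$ and $1\le a,b\le\infty$. Then $M$ is bounded from $L^{d,a}(\R^d)$ to $L^{d,b}(\R^d)$ if and only if $a=1$ and $b=\infty$. In particular,
\begin{equation}\label{rwt}
|\{x: M\chi_F(x)>\alpha\}|\le C\alpha^{-d}|F|
\end{equation}
for all Borel sets $F\subset\R^d$ and $\alpha>0$.
\end{thm}

\begin{thm}\label{improving}
Let $d\ge3$ and let $\mathcal T$ be the closed triangle with vertices
\[
P_1=(0,0),\quad P_2=\Big(\frac1d,\frac1d\Big),\quad P_3=\Big(\frac2{3d-1},\frac{2(d-1)}{d(3d-1)}\Big).
\]
For $1\le p,q\le\infty$, the operator $\overline M$ is bounded from $L^p(\R^d)$ to $L^q(\R^d)$ if and only if $(1/p,1/q)\in\mathcal T\setminus\{P_2\}$.
\end{thm}

Interpolation of \eqref{rwt} with the $L^\infty$ bound recovers the range $p>d$ of \cite{KLO,BGHS,GOS}. Those results are not used here. Our only deep input is the decoupling theorem of Bourgain, Demeter, and Guth \cite{BDG}. Note that Theorem \ref{improving} includes the strong type estimate at $P_3$, which for $d=3$ is the $L^4$--$L^6$ bound.

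As in \cite{KLO}, we estimate $Af$ against $d$-dimensional measures on $\R^{d+1}$. We use a variant of the multiscale frequency decomposition in \cite{GMO}. Each resulting piece $g$ has a natural positive majorant $W$, and refined decoupling \cite{GIOW} gives a good bound for $g$ on the set where $W$ is not much larger than $|g|$. Refined decoupling is combined with bounds on a positive overlap function in \cite{GOS} as well. There the positive function is controlled by a weighted Kakeya-type estimate, proved by induction on the exponent.

We instead replace $A$ by a larger operator $\cA$, the supremum of the averages over all anisotropic neighborhoods of the curve. It has the same frequency decomposition as $A$, and it dominates every $W$ pointwise. So the required bound on $W$ holds automatically on each level set of $\cA f$.

For the endpoints we must also remove the $\vep$-losses of decoupling. At the coarsest scale we do so by a Whitney decomposition and a count of intersections of slabs. At the finest scale we use a localization in the spirit of Tao's $\vep$-removal argument \cite{T}. The first of these steps also describes the nearly extremal level sets. This allows us to reach the strong type estimate at $P_3$, following an idea of Christ \cite{C}.

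\medskip
\noindent\emph{Structure of the paper.}
Section \ref{sec2} introduces the operator $\cA$ and its decomposition. The individual pieces are estimated in Section \ref{sec3}. In Section \ref{sec4} we sum these estimates and give the examples which show that the theorems are sharp.

\section{Reductions and preliminaries}\label{sec2}

Here we pass from $A$ to $\cA$ and break $\cA f$ into pieces to which decoupling applies.

\medskip
\noindent{\bf Notation.}
The constants implicit in $\lesssim$, $\approx$, and $O(\cdot)$ may depend on $\gamma$ and on exponents such as $\vep$, $\kappa$, and $r$, but not on functions, measures, or scales. In Sections \ref{sec3} and \ref{sec4}, exponents denoted by $C$ or $\theta$ are positive, may change from line to line, and depend only on $d$ and $r$. We write $[u]=\max(u,1/u)$ for $u>0$ and $\langle\nu\rangle=1+|\nu|$. For $z=(x,t)\in\R^{d+1}$ and $\xi\in\R^d$ we put
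\[
\Gamma(s)=(\gamma(s),1),\qquad \pi_sz=x-t\gamma(s),\qquad y_j(s,\xi)=\gamma^{(j)}(s)\cdot\xi,
\]
and $y=(y_1,\dots,y_d)$. By \eqref{nonv}, $|y(s,\xi)|\approx|\xi|$, and $\Gamma(s),\dots,\Gamma^{(d)}(s)$ form a basis of $\R^{d+1}$.

\subsection{Normalization and $d$-dimensional measures}
For the upper bounds we may assume that $f\ge0$ and, by outer regularity, that $f$ is lower semicontinuous. By compactness it suffices to consider a short arc around a point $s_\circ$, and a linear change of variables gives $\gamma^{(j)}(s_\circ)=e_j$. We take $\gamma_1$ as the parameter, and then rescale the parameter and the first two coordinates. Thus we may assume that on $[-4,4]$ we have \eqref{nonv} and
\begin{equation}\label{normal}
\gamma_1'=1,\qquad\gamma_2''\ge1,\qquad|\bn(s)\wedge\bn(s')|\gtrsim|s-s'|,
\end{equation}
where $\bn(s)$ is the unit normal to the span of $\Gamma(s),\dots,\Gamma^{(d-1)}(s)$. The last condition holds on a short arc because $\bn'\cdot\Gamma^{(d-1)}=-\bn\cdot\Gamma^{(d)}\ne0$. By positivity we may also take $\psi(s)=(1-s^2)_+^{N_1}$, where $N_1$ is a large integer to be specified. These assumptions are in force until Section \ref{sec:nec}.

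We call a Borel measure $\mu$ on $\R^d\times[1,2]$ \emph{$d$-dimensional} if every ball of radius $\delta$ has measure at most $(2\delta)^d$. For any Borel function $\mathbf t:\R^d\to[1,2]$, the image of Lebesgue measure under $x\mapsto(x,\mathbf t(x))$ is $d$-dimensional. Suppose that the John ellipsoid of a convex body $T\subset\R^{d+1}$ has semi-axes $a_0\ge\dots\ge a_d$. Covering $T$ by balls of radius $a_d$, we get
\begin{equation}\label{convex}
\mu(T)\lesssim a_0a_1\cdots a_{d-1}.
\end{equation}

\subsection{Thickened averages}

\begin{defn}
A \emph{shape} is a tuple $K=(K_1,\dots,K_d)$ with $K_k\in\{1,2,4,\dots\}$. We call $k$ a \emph{corner} of $K$ if $K_k>1$, and call $K$ \emph{trivial} if it has no corner. We set
\[
\rho_k=(K_k\cdots K_d)^{-1},\quad \rho_{d+1}=1,\qquad R_j=(\rho_1\cdots\rho_j)^{-1},\quad R_0=1.
\]
With $v_k=\sum_{j=1}^d\min(j,k)$, we also set
\[
R=R_d=\prod_{k=1}^dK_k^k,\qquad V=R_1\cdots R_d=\prod_{k=1}^dK_k^{v_k}.
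\]
\end{defn}

The sequence $\log R_j$ is concave and nondecreasing. It is linear up to the first corner and between consecutive corners, and constant after the last one. Hence, for two shapes $K$ and $K'$,
\begin{equation}\label{compare}
R_k\lesssim R_k'\text{ at all corners $k$ of $K$}\quad\Longrightarrow\quad R_j\lesssim R_j'\text{ for all $j$}.
\end{equation}

Let $B=2^{d+1}$ and $N_0=d^2+d+2$. Fix a Schwartz function $\varphi\ge0$ on $\R^d$ such that $\int\varphi=1$, $\varphi>0$ on $[-1,1]^d$, and $\widehat\varphi$ is supported in $\{|\xi|\le1/(4B)\}$. For a shape $K$ and $x=\sum_{j=1}^du_j\gamma^{(j)}(s)$, put $\|x\|_s=\max_jR_j|u_j|$ and
\[
\varphi_{s,K}(x)=\frac{V\varphi(R_1u_1,\dots,R_du_d)}{|\det(\gamma'(s),\dots,\gamma^{(d)}(s))|},\qquad w_{s,K}(x)=V(1+\|x\|_s)^{-N_0}.
\]
Then $\widehat{\varphi_{s,K}}(\xi)=\widehat\varphi(Y(s,\xi))$, where $Y_j=y_j/R_j$. With $w(x)=(1+|x|)^{-d-1}$, we define
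\[
\cA f(z)=w*f(x)+\sup_K\int\varphi_{s,K}*f(\pi_sz)\,\psi(s)\,ds
\]
for $f\ge0$ and $z\in\R^d\times[1,2]$. This function is lower semicontinuous. As $K_d\to\infty$, the kernels $\varphi_{s,K}$ form an approximate identity. So Fatou's lemma gives $Af\le\cA f$ for lower semicontinuous $f\ge0$.

\begin{lem}\label{tails}
For every shape $K$ we have $\int w_{s,K}*f(\pi_sz)\psi(s)\,ds\lesssim\cA f(z)$.
\end{lem}

\begin{proof}
We have $w_{s,K}\lesssim\sum_{l\ge0}2^{-lN_0}V\chi_{\{\|x\|_s\le2^l\}}$. If $2^l\rho_1\le1$, let $K'$ be the shape with $\rho_j'=\min(1,2^l\rho_j)$. Then $2^{-ld}R_j\le R_j'\le2^{-l}R_j$ for $j\ge 1$, so the $l$-th term is $O(2^{l(d^2-N_0)}\varphi_{s,K'})$. If $2^l\rho_1>1$, then $V\le2^{ld^2}$. Since $|x|\lesssim\|x\|_s$, the $l$-th term is then $O(2^{-l}w)$. Finally, $w*f(\pi_sz)\approx w*f(x)$, and we sum over $l$.
\end{proof}

\subsection{Decomposition on the Fourier side}
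For $b\ge1$ we set
\[
\Omega_K(b)=\{y\in\R^d:|y_j|\le bR_j\text{ for all }j,\ \ |y_k|\ge R_k/b\text{ at all corners }k\}.
\]
The sets $\Omega_K(2^d)$ cover $\R^d$. Indeed, given $y$, let $\log\widetilde R_j$ be the least concave nondecreasing sequence with $\widetilde R_0=1$ and $\widetilde R_j\ge|y_j|$. Put $\widetilde\rho_j=\widetilde R_{j-1}/\widetilde R_j$ and $\widetilde\rho_{d+1}=1$. By minimality, $|y_k|=\widetilde R_k$ whenever $\widetilde\rho_k<\widetilde\rho_{k+1}$. Rounding each $\widetilde\rho_j$ down to a power of $2$ gives a shape with $y\in\Omega_K(2^d)$.

If $\Omega_K(B)$ meets $\Omega_{K'}(B)$, then $R_j\approx R_j'$ for all $j$ by \eqref{compare}. Consequently there is a partition of unity $\sum_K\beta_K(y)=1$ with $\supp\beta_K\subset\Omega_K(B)$, such that each derivative of $\beta_K$ in the variables $Y_j=y_j/R_j$ is bounded uniformly in $K$.

Suppose that $|y_i(c,\xi)|\lesssim R_i$ for all $i$. Since $R_i\le R_j\rho_{j+1}^{j-i}$ for $i>j$ and $|\xi|\lesssim R$, Taylor's formula gives
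\begin{equation}\label{taylor}
|y_j(s,\xi)-y_j(c,\xi)|\lesssim R_j|s-c|/\rho_{j+1}\quad\text{if }|s-c|\lesssim\rho_{j+1}.
\end{equation}
We set
\[
\sigma=\vep_\circ\rho_2,\qquad\cC_K=\sigma\Z\cap[-1,1].
\]
Here the dyadic constant $\vep_\circ$ is so small that $y(s,\xi)\in\Omega_K(B)$ and $|s-c|\le\sigma$ imply $y(c,\xi)\in\Omega_K(2B)$.

\begin{lem}\label{overlap}
For each $\xi$ and each value of $K_1$, there are $O(1)$ pairs $(K,c)$ with $c\in\cC_K$ and $y(c,\xi)\in\Omega_K(4B)$.
\end{lem}

\begin{proof}
Let $C_1$ be a large constant. There are $O(1)$ pairs with $K_2,\dots,K_d\le C_1$. For any other pair, let $k\ge2$ be the first index with $K_k>C_1$, so that $\rho_k\approx\rho_2$. By \eqref{taylor}, $|y_k(\cdot,\xi)|\gtrsim R_k$ on an interval of length $\approx\rho_{k+1}$ centered at $c$. Since $\partial_sy_{k-1}=y_k$ and $|y_{k-1}(c,\xi)|\lesssim R_k\rho_k$, the function $y_{k-1}(\cdot,\xi)$ has a zero $s'$ with $|s'-c|\lesssim\rho_k\le\rho_{k+1}/C_1$.

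Let $m\ge k$ be the last corner. Then $\rho_{m+1}=1$, so $y_m(\cdot,\xi)$ does not vanish within a fixed distance of $s'$. By Rolle's theorem, $y_{k-1}(\cdot,\xi)$ has at most $d$ zeros there. Thus only $O(1)$ points $s'$ arise.

Suppose that $(K,c)$ and $(K',c')$ give the same $s'$, and that $\rho_2\le\rho_2'$. Then $|c-c'|\lesssim\rho_2'$. So $|y_j(c,\xi)|\lesssim R_j'$ by \eqref{taylor}, and $R_j\lesssim R_j'$ by \eqref{compare}. As $R_2=K_1\rho_2^{-2}$ and $K_1=K_1'$, we get $\rho_2\approx\rho_2'$. We may now reverse the roles and obtain $R_j\approx R_j'$ for all $j$. Hence each $s'$ comes from $O(1)$ pairs.
\end{proof}

Let $N=N(d)$ be a large integer, to be chosen in Section \ref{sec4}. We put $n=N+N_0+d+3$ and $N_1=2n+1$. For $c\in\cC_K$, let $\psi_c=\sigma^{-1}\int_{c-\sigma}^{c+\sigma}\psi>0$.

\begin{lem}\label{decomp}
Let $f=\chi_F$ with $0<|F|<\infty$. For every nontrivial shape $K$ and every $\nu\in\Z^{d+1}$ there are functions $f_c=f_{K,\nu,c}$, $c\in\cC_K$, with the following properties. Set
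\[
g_c=\sigma f_c\circ\pi_c,\qquad W_c=\sigma K_1^{-N_0}\psi_c\,(w_{c,K}*f)\circ\pi_c,
\]
$g_{K,\nu}=\sum_cg_c$, and $W_K=\sum_cW_c$. Then
\begin{enumerate}
\item[(a)] $\supp\widehat{f_c}\subset\{\xi:y(c,\xi)\in\Omega_K(2B)\}$ and $|\widehat{f_c}|\lesssim(K_1\langle\nu\rangle)^{-N}|\widehat f\,|$;
\item[(b)] $|g_c|\le W_c\lesssim\sigma$ on $\R^{d+1}$;
\item[(c)] $W_K\lesssim\cA f$ and $W_K\lesssim\sigma V|F|$ on $\R^d\times[1,2]$;
\item[(d)] $\cA f\lesssim w*f+\sum_{K_2,\dots,K_d}\sup_{K_1,\nu}|g_{K,\nu}|$ on $\R^d\times[1,2]$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the term of a shape $K'$ in the definition of $\cA f$. We multiply the symbol $\widehat\varphi(y_1/R_1',\dots,y_d/R_d')$ by $\sum_K\beta_K(y)$. By \eqref{compare}, the $K$-th product vanishes unless $R_j\lesssim R_j'$ for all $j$. In that case the symbol is a uniformly smooth function of $Y=(y_j/R_j)_j$. So on $[-B,B]^d$ it is the sum of a Fourier series in $e^{i\nu'\cdot Y/B}$, $\nu'\in\Z^d$, whose coefficients are $O(\langle\nu'\rangle^{-4n})$ uniformly in $K$ and $K'$. Therefore
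\[
\cA f(z)\lesssim w*f(x)+\sum_{K,\nu'}\langle\nu'\rangle^{-4n}\Big|\int e^{ix\cdot\xi}m_{K,\nu'}(t,\xi)\widehat f(\xi)\,d\xi\Big|,
\]
where, with $\widetilde\beta(Y)=\beta_K(y)e^{i\nu'\cdot Y/B}$,
\[
m_{K,\nu'}(t,\xi)=\int e^{-it\gamma(s)\cdot\xi}\,\widetilde\beta(Y(s,\xi))\psi(s)\,ds.
\]

Take $\chi\in C_0^\infty((-1,1))$ with $\sum_{l\in\Z}\chi(\cdot-l)=1$, and insert $\sum_c\chi((s-c)/\sigma)$ in the last integral. Define the matrix $\mathrm L(u)$, $|u|\le1$, by $Y(c+\sigma u,\xi)=\mathrm L(u)Y(c,\xi)$. We have $\sigma R_{j+1}\le R_j$ for $1\le j<d$, and $\gamma^{(d+1)}$ is a combination of $\gamma',\dots,\gamma^{(d)}$ with smooth coefficients. So $\mathrm L$ solves a linear differential equation with uniformly smooth coefficients. Thus $\mathrm L$, $\mathrm L^{-1}$, and their derivatives are $O(1)$. Since $\sigma R_1=\vep_\circ K_1$, the $c$-th term of $m_{K,\nu'}$ equals $\sigma\psi_ce^{-it\gamma(c)\cdot\xi}b_c(t,Y(c,\xi))$, where
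\[
b_c(t,Y)=\int\exp\Big(\!-it\vep_\circ K_1\!\int_0^u(\mathrm L(u')Y)_1\,du'\Big)\widetilde\beta(\mathrm L(u)Y)\chi(u)\frac{\psi(c+\sigma u)}{\psi_c}\,du.
\]
The last quotient is bounded in $C^{2n}([-1,1])$, because $\psi$ is a nonnegative polynomial on $[c-\sigma,c+\sigma]\cap[-1,1]$. If $K_1>1$, then $|(\mathrm L(u)Y)_1|\approx1$ on the support of the integrand, and we integrate by parts $2n$ times. In all cases,
\[
\|b_c\|_{C^n([1/2,4]\times\R^d)}\lesssim K_1^{-n}\langle\nu'\rangle^{3n}.
\]
Hence $b_c(t,Y)=\sum_{l\in\Z}e^{ilt}b_{c,l}(Y)$ for $t\in[1,2]$, with $\|b_{c,l}\|_{C^{N_0}}\lesssim K_1^{-n}\langle\nu'\rangle^{3n}\langle l\rangle^{N_0-n}$. For $\nu=(\nu',l)$ and a small constant $\vep'$ we define
\[
\widehat{f_c}(\xi)=\vep'K_1\langle\nu\rangle^{d+2}\langle\nu'\rangle^{-4n}\psi_c\,b_{c,l}(Y(c,\xi))\widehat f(\xi).
\]
The kernel of the multiplier $b_{c,l}(Y(c,\cdot))$ is $O(\|b_{c,l}\|_{C^{N_0}}w_{c,K})$. This gives (a) and (b). It also shows that the trivial shape contributes $O(w*f)$. Since $\sum_{K_1,\nu}K_1^{-1}\langle\nu\rangle^{-d-2}<\infty$, we obtain (d).

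For $|s-c|\le\sigma$, the bounds on $\mathrm L^{\pm1}$ show that $\|\cdot\|_s\approx\|\cdot\|_c$. Hence $\|\gamma(s)-\gamma(c)\|_c\lesssim\sigma R_1\le K_1$, and
\[
w_{c,K}*f(\pi_cz)\lesssim K_1^{N_0}w_{s,K}*f(\pi_sz),\quad t\in[1,2].
\]
The first bound in (c) now follows from Lemma \ref{tails}. For the second, note that $\|x\|_c\gtrsim R_1|x|$, that $\sigma R_1\ge\vep_\circ$, and that the numbers $t\gamma_1(c)$ are $\sigma$-separated. Thus $\sum_cw_{c,K}(x-t\gamma(c))\lesssim V$.
\end{proof}

Let $E_{K,\nu}=\sum_c\|f_c\|_2^2$. For a nontrivial shape, $|y|\approx R$ on $\Omega_K(2B)$. So (a) and Lemma \ref{overlap} give
\begin{equation}\label{energy}
E_{K,\nu}\lesssim(K_1\langle\nu\rangle)^{-2N}\int_{|\xi|\approx R}|\widehat f\,|^2\,d\xi,\qquad\sum_{K,\nu}K_1^NE_{K,\nu}\lesssim|F|.
\end{equation}

\subsection{Boxes and slowly varying weights}
Fix $K$ and $\nu$. From now on an \emph{interval} is a half-open dyadic interval $J$ which meets $\cC_K$ and has length $|J|\in[\rho_2,1]$. Its center is denoted by $c_J$. We put
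\[
g_J=\sum_{c\in J}g_c,\qquad W_J=\sum_{c\in J}W_c,\qquad E_J=\sum_{c\in J}\|f_c\|_2^2.
\]
By (b), Plancherel's theorem, and Lemma \ref{overlap},
\begin{equation}\label{basic}
|g_J|\le W_J\lesssim|J|,\qquad\sup_{t\in\R}\|g_J(\cdot,t)\|_2^2\lesssim\rho_2^2E_J.
\end{equation}

For $\rho_k\le\delta\le\rho_{k+1}$ with $2\le k\le d$, let
\[
R_j(\delta)=R_k\delta^{k-j}\quad(0\le j\le k),\qquad R_j(\delta)=R_j\quad(k\le j\le d).
\]
This is nondecreasing in $j$ and $\delta$. Also, $R_j(\delta)\ge R_j$ and $\delta R_{j+1}(\delta)\le R_j(\delta)$. We define
\[
\Theta_J=\{\zeta\in\R^{d+1}:|\Gamma^{(j)}(c_J)\cdot\zeta|\le R_j(|J|),\ 0\le j\le d\}.
\]
For $z=\sum_{j=0}^du_j\Gamma^{(j)}(c_J)$ we put $\|z\|_J=\max_jR_j(|J|)|u_j|$, and we note that $u_0=t$. The unit ball $T_J$ of this norm is comparable to the polar body of $\Theta_J$. By Taylor's formula, replacing $c_J$ by another point of $J$ changes $\Theta_J$ and $\|\cdot\|_J$ only by bounded factors. It follows that $\widehat{g_J}$ is supported in a fixed dilate of $\Theta_J$, and that
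\[
\|z\|_{J'}\lesssim\|z\|_J\quad(J'\subset J),\qquad\|\pi_cz\|_c\lesssim\|z\|_J\quad(c\in J).
\]

We say that a positive function $U$ on $\R^{d+1}$ is \emph{$J$-slow} if
\[
U(z+z')\lesssim(1+\|z'\|_J)^CU(z)
\]
with uniform constants. Sums of $J$-slow functions, fixed real powers of them, and products of boundedly many of them are $J$-slow. A $J'$-slow function is $J$-slow when $J'\subset J$. The functions $W_J$ and
\[
\omega(z)=(1+|t|)^{-2}
\]
are $J$-slow.

Let $p\ge1$. The Fourier support of $g_J$ and H\"older's inequality show that $|g_J|^p\lesssim_m|g_J|^p*|T_J|^{-1}(1+\|\cdot\|_J)^{-m}$ for any $m$. Hence, if $U$ is $J$-slow,
\begin{equation}\label{loc}
|g_J(z)|^pU(z)\lesssim\frac1{|T_J|}\int(|g_J|^pU)(z+z')(1+\|z'\|_J)^{-d-2}\,dz'.
\end{equation}
If $\mu$ is $d$-dimensional, then $\mu(z+T_J)\lesssim R|T_J|$ by \eqref{convex}. Therefore
\begin{equation}\label{tomu}
\int|g_J|^pU\,d\mu\lesssim R\int|g_J|^pU\,dz.
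\end{equation}
We shall also use
\[
g_J^*(z)=\sup_{z'}|g_J(z+z')|(1+\|z'\|_J)^{-N_0},
\]
which satisfies $g_J^*(z+z')\le(1+\|z'\|_J)^{N_0}g_J^*(z)$. Let $r\ge2$, $p=2r-2$, and $U=W_J^{2-r}\omega$. Taking $m=N_0p\ge N_0(r-2)+d+4$ above, we see that \eqref{loc} then holds with $g_J^*$ on the left. So
\begin{equation}\label{peetre}
\int(g_J^*)^{2r-2}W_J^{2-r}\omega\,dz\lesssim\Phi_r(J):=\int|g_J|^{2r-2}W_J^{2-r}\omega\,dz.
\end{equation}

\section{Weighted decoupling estimates}\label{sec3}

In this section $K$ and $\nu$ are fixed, and we write $g=g_{K,\nu}$, $W=W_K$, and $E=E_{K,\nu}$. The letter $\tau$ denotes intervals of length $\rho_d$. We set
\[
q_k=\frac{k(k+1)}2+1,\qquad\fc_K=R^{-d}K_d^{d(d+1)/2}\approx R|T_\tau|,\qquad\fN=K_1VE/K_2.
\]
Our goal is the following two propositions. It is essential that neither loses a factor $K_d^\vep$.

\begin{prop}\label{level}
Let $2<r<q_d$, $\lambda>0$, and $0<\eta\le1$, and let $\mu$ be $d$-dimensional. Put
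\[
X=\{z\in\R^d\times[1,2]:|g(z)|>\eta\lambda,\ W(z)\le\lambda\},\qquad S=R\lambda^{-r}\sum_\tau\Phi_r(\tau).
\]
Then $\mu(X)\lesssim\eta^{-C}S$. Moreover, for every $L\ge1$, the set $X$ is covered by a set of $\mu$-measure $O(\eta^{-C}L^{-\theta}S)$ together with $O(L^CS/\fc_K)$ translates of the boxes $T_\tau$.
\end{prop}

\begin{prop}\label{chain}
Let $2<r_2\le\dots\le r_d$ with $r_k\le q_k$. Then, for every $\vep>0$,
\[
\sum_\tau\Phi_{r_d}(\tau)\lesssim K_2^\vep\,(K_3\cdots K_{d-1})^\vep\,E\prod_{k=2}^dK_k^{-r_k}.
\]
If $r_2=4<r_3$, the factor $K_2^\vep$ can be replaced by $(1+\fN)^\vep$.
\end{prop}

\subsection{Decoupling with weights}
We use the decoupling theorem for the curve $\gamma_\circ(u)=(u,u^2/2!,\dots,u^k/k!)$ in the following standard form (see also \cite{GLYZ}).

\begin{thm}[\cite{BDG}]\label{bdg}
Let $2\le p\le k(k+1)$ and $A_0,L\ge1$. Let $u$ range over an $L^{-1}$-separated subset of $[-1,1]$. Suppose that $h_u\in L^p(\R^k)$ has Fourier support in
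\[
\Big\{\gamma_\circ(u)+\sum_{i=1}^ka_i\gamma_\circ^{(i)}(u):|a_i|\le A_0L^{-i}\Big\}.
\]
Then $\|\sum_uh_u\|_p\le C_{\vep,k,A_0}L^\vep(\sum_u\|h_u\|_p^2)^{1/2}$ for every $\vep>0$.
\end{thm}

The next lemma is a form of refined decoupling; compare \cite{GIOW,CLPY,GOS}. The passage from curves to cones is by the iteration of Pramanik and Seeger \cite{PS}. The only property of the functions $f_c\in L^2$ which we use is that $y(c,\xi)\in\Omega_K(4B)$ on $\supp\widehat{f_c}$.

\begin{lem}\label{dec}
Let $2\le k\le d$, $2<r\le q_k$, and $\rho_k\le\delta'\le\delta\le\rho_{k+1}$. Let $J$ be an interval of length $\delta$, and let $J'$ range over its subintervals of length $\delta'$. Suppose that $U_{J'}$ and $U$ are $J'$-slow for every $J'$. Then, for every $\vep>0$,
\[
\int|g_J|^{2r-2}\Big(\sum_{J'}U_{J'}\Big)^{2-r}U\,dz\lesssim\Big(\frac\delta{\delta'}\Big)^\vep\sum_{J'}\int|g_{J'}|^{2r-2}U_{J'}^{2-r}U\,dz.
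\]
\end{lem}

\begin{proof}
Let $p=2r-2\le k(k+1)$. Absorbing $U^{1/(2-r)}$ into $U_{J'}$, we may assume $U=1$. For $J_1\subset J$ we write $U_{J_1}=\sum_{J'\subset J_1}U_{J'}$. Let $L$ be a large dyadic constant depending on $\vep$. We begin with three reductions, each of which costs a constant depending on $L$.

First, if $J$ is split into $m$ intervals $J_i$, then
\[
|g_J|^pU_J^{2-r}\le m^p\sum_i|g_{J_i}|^pU_{J_i}^{2-r}.
\]
So we may assume that $\delta\le L^{-k}\rho_{k+1}$ and that $\delta/\delta'$ is a power of $L$. In particular, $k$ is a corner.

Secondly, we replace $U_{J'}(z)$ by the comparable function
\[
\sup_{z'}U_{J'}(z+z')(1+L^{-k}\|z'\|_{J'})^{-C}.
\]
Thus we may assume
\begin{equation}\label{slower}
U_{J'}(z+z')\le(1+L^{-k}\|z'\|_{J'})^CU_{J'}(z).
\end{equation}

Thirdly, let $c\in J$, $\zeta\in\supp\widehat{g_c}$, and $P(s)=\Gamma(s)\cdot\zeta$. Then $|P^{(k)}(c)|\approx R_k$, and by \eqref{taylor} the function $P^{(k)}$ varies by $O(L^{-k}R_k)$ on $J$. We decompose using the $O(L^k)$ relevant multipliers $\chi(L^kR_k^{-1}\Gamma^{(k)}(c_J)\cdot\zeta-l)$, $l\in\Z$. Each acts by convolution with a rapidly decaying density along the vector $L^kR_k^{-1}\Gamma^{(k)}(c_J)$, whose $\|\cdot\|_{J'}$ norm is $O(L^k)$. So each is bounded on $L^p(U_{J'}^{2-r})$. Hence we may assume that there is a number $R_*$ with $|R_*|\approx R_k$ such that
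\[
P^{(k)}(s)=R_*+O(L^{-k}R_k),\quad s\in J,
\]
for all the frequencies $\zeta$ which occur.

From here on the implicit constants are independent of $L$. Let $J_1\subset J$ have length $\delta_1\ge L\delta'$, and let $J_2$ range over its subintervals of length $\delta_1/L$. Put
\[
\mathbf v_m=R_*^{-1}\delta_1^{-m}\Gamma^{(k-m)}(c_{J_1}),\quad1\le m\le k,
\]
so that $\|\mathbf v_m\|_{J_1}\approx1$. For $\zeta\in\supp\widehat{g_{J_2}}$ and $u=(c_{J_1}-c_{J_2})/\delta_1$, Taylor's formula at $c_{J_2}$ gives
\[
\mathbf v_m\cdot\zeta=\frac{u^m}{m!}+\sum_{i=1}^ma_i\frac{u^{m-i}}{(m-i)!}+O(L^{-k}),\qquad a_i=\frac{P^{(k-i)}(c_{J_2})}{R_*\delta_1^i}=O(L^{-i}).
\]
Let $\chi_0\ne0$ be a Schwartz function on $\R^k$ with Fourier support in the unit ball. For fixed $z$, Theorem \ref{bdg} applies to the functions
\[
h_{J_2}(\alpha)=g_{J_2}\Big(z+\sum_m\alpha_m\mathbf v_m\Big)\chi_0(L^{-k}\alpha),\quad\alpha\in\R^k.
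\]
Following it by H\"older's inequality, we get
\[
\Big\|\sum_{J_2}h_{J_2}\Big\|_p^p\lesssim L^{\vep/2}\Big(\sum_{J_2}\|h_{J_2}\|_p^2\Big)^{r-1}\le L^{\vep/2}U_{J_1}(z)^{r-2}\sum_{J_2}\|h_{J_2}\|_p^p\,U_{J_2}(z)^{2-r}.
\]
We divide by $U_{J_1}(z)^{r-2}$ and integrate in $z$. By \eqref{slower}, translation by $\sum_m\alpha_m\mathbf v_m$ changes the weights by at most a factor $O((1+L^{-k}|\alpha|)^C)$. Therefore
\[
\int|g_{J_1}|^pU_{J_1}^{2-r}\,dz\le C_\vep L^{\vep/2}\sum_{J_2}\int|g_{J_2}|^pU_{J_2}^{2-r}\,dz.
\]
We choose $L$ with $C_\vep\le L^{\vep/2}$ and iterate.
\end{proof}

\subsection{Proof of Proposition \ref{level}}
For $L\ge1$ let
\[
\cY_\tau(L)=\{z\in\R^d\times[1,2]:g_\tau^*(z)>\lambda/L,\ W_\tau(z)\le\lambda\}.
\]
On $\cY_\tau(L)+T_\tau$ we have $g_\tau^*\gtrsim\lambda/L$, $W_\tau\lesssim\lambda$, and $\omega\approx1$. So \eqref{peetre} gives
\begin{equation}\label{Y}
\sum_\tau|\cY_\tau(L)+T_\tau|\lesssim L^{2r-2}S/R.
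\end{equation}

Given $z\in X$, choose $\tau_0$ which maximizes $g_\tau^*(z)$. A Whitney decomposition around $\tau_0$ groups all the $\tau$ into disjoint intervals $J$. There are $O(1)$ of them of each length $2^l\rho_d$, $l\ge0$, and $\dist(J,\tau_0)\ge|J|$ when $l\ge1$. One of them satisfies
\begin{equation}\label{large}
|J|=2^l\rho_d,\qquad|g_J(z)|\gtrsim(l+1)^{-2}\eta\lambda.
\end{equation}
Put $L_l=2^{l/(8r)}$. Let $X_l'$ be the set of $z\in X$ for which some interval $J$ satisfies \eqref{large} and $g_\tau^*(z)\le\lambda/L_l$ for all $\tau\subset J$. Let $X_l''$ be the union of the sets $\cY_\tau(L_l)\cap\cY_{\tau'}(L_l)$ with $\dist(\tau,\tau')\ge2^l\rho_d$, where no separation is required if $l=0$. By the choice of $\tau_0$, our point $z$ belongs to $X_l'\cup X_l''$. We claim that
\begin{equation}\label{claim}
\mu(X_l'\cup X_l'')\lesssim\eta^{-C}2^{-\theta l}S.
\end{equation}

To estimate $\mu(X_l')$ we use the $\tau$-slow weights $U_\tau=W_\tau(1+L_lg_\tau^*/\lambda)$. They satisfy
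\[
U_\tau\ge W_\tau,\qquad|g_\tau|^2/U_\tau\le\lambda/L_l.
\]
If $z\in X_l'$ and $J$ is the associated interval, then $\sum_{\tau\subset J}U_\tau(z)\le2\lambda$. We apply \eqref{tomu}, and then Lemma \ref{dec} with $k=d$ and the exponent $q_d$. This gives
\begin{align*}
\big((l+1)^{-2}\eta\big)^{2q_d-2}\lambda^{q_d}\mu(X_l')
&\lesssim R\sum_{|J|=2^l\rho_d}\int|g_J|^{2q_d-2}\Big(\sum_{\tau\subset J}U_\tau\Big)^{2-q_d}\omega\,dz\\
&\lesssim2^{\vep l}R\sum_\tau\int|g_\tau|^{2q_d-2}U_\tau^{2-q_d}\omega\,dz\\
&\le2^{\vep l}R\,(\lambda/L_l)^{q_d-r}\sum_\tau\Phi_r(\tau).
\end{align*}
Since $r<q_d$, a small $\vep$ yields the bound in \eqref{claim}.

We turn to $X_l''$. Let $b=(R\rho_d)^{-1}$. For a small constant $\vep'$, the box $T_\tau$ contains the set
\[
\{z:|z|\le\vep'b,\ |\bn(c_\tau)\cdot z|\le\vep'/R\}.
\]
Tile $\R^{d+1}$ by cubes $Q$ of side $b$. Let $m_{Q,\tau}$ be the number of slabs $\{i\le R\,\bn(c_\tau)\cdot z<i+1\}$, $i\in\Z$, which meet $\cY_\tau(L_l)\cap Q$, and let $m_Q=\sum_\tau m_{Q,\tau}$. Then
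\[
m_{Q,\tau}b^d/R\lesssim|(\cY_\tau(L_l)+T_\tau)\cap3Q|,
\]
and so $\sum_Qm_Qb^d\lesssim L_l^{2r-2}S\le 2^{l/4}S$ by \eqref{Y}.

By \eqref{normal}, two slabs associated with a pair $\tau,\tau'$ in the definition of $X_l''$ meet $Q$ within a box of dimensions $\approx R^{-1}\times2^{-l}b\times b\times\dots\times b$. By \eqref{convex}, this box has measure $O(2^{-l}b^d)$. We also have $\mu(Q)\lesssim b^d$. Hence
\[
\mu(X_l''\cap Q)\lesssim b^d\min(1,2^{-l}m_Q^2)\le2^{-l/2}m_Qb^d.
\]
Summing over $Q$ gives $\mu(X_l'')\lesssim2^{-l/4}S$, and \eqref{claim} is proved.

The first assertion follows by summing \eqref{claim} over $l$. For the second, \eqref{Y} shows that $\bigcup_\tau\cY_\tau(L)$ is covered by $O(L^{2r-2}S/\fc_K)$ translates of the boxes $T_\tau$. If $z\in X$ lies outside this union, then $|g_\tau(z)|\le\lambda/L$ for all $\tau$. So \eqref{large} forces $2^l(l+1)^2\gtrsim\eta L$, and we sum \eqref{claim} over these $l$ only. \qed

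\subsection{The finest scale}
The next lemma replaces the loss $K_2^\vep$ by $(1+\fN)^\vep$.

\begin{lem}\label{finest}
Let $r>4$ and $|J|=\rho_3$. Then, for every $\vep>0$,
\[
\Phi_r(J)\lesssim(1+\fN)^\vep\rho_3^{r-4}\rho_2^4E_J.
\]
\end{lem}

\begin{proof}
For $0<a\le1$ and $i_0\in\Z$, let
\[
Z=\{z:|g_J(z)|>a\rho_3,\ i_0\le t<i_0+1\}.
\]
Let $Z_\circ\subset Z$ be a set of $m\ge 1$ points which are $1$-separated in $\|\cdot\|_J$. We claim that, for every $\kappa>0$,
\begin{equation}\label{sparse}
|T_J|(a\rho_3)^6\sum_{z\in Z_\circ}W_J(z)^{-2}\lesssim(m/a)^\kappa\rho_2^4E_J.
\end{equation}

Let us assume this for now. We have $W_J\lesssim\rho_3$ and $|T_J|^{-1}\approx K_1K_2^3V$. So \eqref{sparse} with $\kappa=1/2$ gives $m\lesssim\fN^2a^{-13}$. We may therefore take $Z_\circ$ maximal, so that $Z\subset Z_\circ+T_J$. Since $W_J$ is $J$-slow, \eqref{sparse} with a small $\kappa$ yields
\[
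\int_{Z\cap\{|g_J|\lesssim a\rho_3\}}|g_J|^6W_J^{-2}\,dz\lesssim\big((1+\fN)/a\big)^\vep\rho_2^4E_J.
\]
On this set $(|g_J|^2/W_J)^{r-4}\omega\lesssim(a\rho_3)^{r-4}\langle i_0\rangle^{-2}$. We may assume $\vep<r-4$, and summation over dyadic $a$ and over $i_0$ proves the lemma.

It remains to show \eqref{sparse}. Let $C_1$ be a large constant and $H=C_1/a$. Let $\ell$ be the smaller of $K_2$ and the least dyadic number above $C_1^2m^2a^{-2}$. Put $h=(\ell/K_2)^2$. We call $c\in J\cap\cC_K$ \emph{bad} if there are $z,z'\in Z_\circ$ with
\[
|t-t'|\ge h,\qquad\|\pi_c(z-z')\|_c\le2H,
\]
and \emph{good} otherwise. If $\ell=K_2$, then $h=1$ and no $c$ is bad.

Suppose that $\ell<K_2$. Fix a pair with $|t-t'|\ge h$ and write $z-z'=(\bar x,\bar t)$. The functional $x\mapsto x_2-\gamma_2'(c)x_1$ annihilates $\gamma'(c)$. So, if this pair makes $c$ bad,
\[
G(c):=\bar x_2-\bar t\gamma_2(c)-\gamma_2'(c)(\bar x_1-\bar t\gamma_1(c))=O(H/R_2).
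\]
By \eqref{normal}, $G'(c)=\bar t\gamma_2''(c)(c-c_*)$ for some $c_*\in\R$. Thus these $c$ lie in two segments of length $O((H/(R_2h))^{1/2})$, which is $O(H^{1/2}\rho_3/\ell)$. Since $\sigma\le\rho_3/\ell$, we obtain
\begin{equation}\label{bad}
\sigma\cdot\#\{\text{bad }c\}\lesssim m^2H^{1/2}\rho_3/\ell\le a\rho_3/C_1.
\end{equation}

For $i\in\Z$, let $Z_i=Z_\circ\cap\{ih\le t<(i+1)h\}$ and
\[
O_{c,i}=\bigcup_{z\in Z_i}\{x:\|x-\pi_cz\|_c\le H\},\qquad\phi_{c,i}=\chi_{O_{c,i}}*\varphi_{c,K}.
\]
Then $0\le\phi_{c,i}\le1$, and $\phi_{c,i}(\pi_cz)=1+O(1/H)$ for $z\in Z_i$. If $c$ is good, then $O_{c,i}\cap O_{c,i'}=\emptyset$ for $|i-i'|\ge2$, so $\sum_i\phi_{c,i}\le2$.

Put $f_c^i=f_c\phi_{c,i}$ for good $c$, and $f_c^i=0$ otherwise. We define $g_J^i$ and $E_J^i$ from these functions and leave $W_c$ unchanged. By the choice of $\varphi$, we have $y(c,\xi)\in\Omega_K(4B)$ on the Fourier support of $f_c^i$. Hence \eqref{basic}, \eqref{loc}, and Lemma \ref{dec} hold for $g^i$. Moreover, $\sum_iE_J^i\le2E_J$. If $C_1$ is large, \eqref{bad} shows that $|g_J^i|\ge a\rho_3/2$ on $Z_i$.

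Let $J'$ range over the subintervals of $J$ of length $\rho_3/\ell$. Since $R_0(\rho_3/\ell)=K_1/h$, the function $\omega_i=(1+|t/h-i|)^{-2}$ is $J'$-slow. We use in turn \eqref{loc}, Lemma \ref{dec} with $k=2$ and the exponent $q_2=4$, and \eqref{basic}:
\begin{align*}
|T_J|(a\rho_3)^6\sum_{z\in Z_i}W_J(z)^{-2}
&\lesssim\int|g_J^i|^6W_J^{-2}\omega_i\,dz
\lesssim\ell^{\kappa/2}\sum_{J'}\int|g_{J'}^i|^6W_{J'}^{-2}\omega_i\,dz\\
&\lesssim\ell^{\kappa/2}(\rho_3/\ell)^2h\rho_2^2E_J^i=\ell^{\kappa/2}\rho_2^4E_J^i.
\end{align*}
As $\ell\lesssim(m/a)^2$, summation over $i$ gives \eqref{sparse}.
\end{proof}

\subsection{Proof of Proposition \ref{chain}}
By \eqref{basic} we have
\[
\Phi_r(J)\lesssim|J|^{r-r'}\Phi_{r'}(J)\quad(2\le r'\le r),\qquad\Phi_2(J)\lesssim\rho_2^2E_J.
\]
Let $\Sigma_k=\sum_{|J|=\rho_k}\Phi_{r_k}(J)$. These inequalities and Lemma \ref{dec}, with $U_{J'}=W_{J'}$ and $U=\omega$, give
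\[
\Sigma_2\lesssim\rho_2^{r_2}E,\qquad\Sigma_{k+1}\lesssim K_k^\vep\rho_{k+1}^{r_{k+1}-r_k}\Sigma_k\quad(2\le k<d).
\]
Since $\rho_2^{r_2}\prod_{k=3}^d\rho_k^{r_k-r_{k-1}}=\prod_{k=2}^dK_k^{-r_k}$, the first assertion follows. For the second we bound $\Sigma_3$ by Lemma \ref{finest} instead. \qed

\section{Proof of Theorems \ref{max} and \ref{improving}}\label{sec4}

We first prove the upper bounds and then give the counterexamples.

\subsection{Sufficiency}
Let $f=\chi_F$ with $0<|F|<\infty$, and let $\mu$ be $d$-dimensional. For $\lambda\in2^{\Z}$ and a small constant $\vep_1$, we set
\[
X_\lambda=\{z\in\R^d\times[1,2]:\lambda<\cA f(z)\le2\lambda,\ w*f(x)\le\vep_1\lambda\}.
\]
By (c) and (d) of Lemma \ref{decomp}, on $X_\lambda$ we have $W_K\le C_2\lambda$ for all $K$, and
\[
\lambda\lesssim\sum_{K_2,\dots,K_d}\sup_{K_1,\nu}|g_{K,\nu}|.
\]
Suppose that the numbers $D=D(\lambda,K_2,\dots,K_d)\ge1$ satisfy
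\begin{equation}\label{Dsum}
\sum_{K_2,\dots,K_d}D^{-\kappa}\lesssim_\kappa1\quad\text{for every }\kappa>0.
\end{equation}
Then, for any $\kappa>0$ and a suitable $\eta\approx_\kappa D^{-\kappa}$, the set $X_\lambda$ is covered by the sets
\[
X_{\lambda,K,\nu}=\{z\in\R^d\times[1,2]:|g_{K,\nu}|>\eta C_2\lambda,\ W_K\le C_2\lambda\}.
\]
We apply Proposition \ref{level} to them with $r=r_d$, and bound $S$ by Proposition \ref{chain}. The two theorems use different choices of $D$ and $r_k$.

\subsubsection*{Proof of \eqref{rwt}}
Take $D=K_2\cdots K_{d-1}[\lambda K_d]$, which satisfies \eqref{Dsum}. Let $r_k=k+1/2$ for $2\le k<d$. Let $r_d=d+1/4$ if $\lambda K_d\ge1$, and $r_d=d-1/4$ otherwise. These exponents are admissible because $d\ge3$. Since $R=\prod_kK_k^k$, we get
\[
S\lesssim\lambda^{-d}K_1D^{-1/4}E_{K,\nu}.
\]
With a small $\kappa$ it follows that
\begin{equation}\label{diag}
\mu(X_\lambda)\lesssim\lambda^{-d}\sum_{K,\nu}K_1D^{-1/8}E_{K,\nu}\lesssim\lambda^{-d}\sum_KK_1^{-1}D^{-1/8}\int_{|\xi|\approx R}|\widehat f\,|^2\,d\xi,
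\end{equation}
where we used \eqref{energy}.

To prove \eqref{rwt} we may assume that $F$ is open and $\alpha\in2^\Z$. Let $f_j=\chi_F(2^j\cdot)$, so that $A\chi_F(2^jx,2^jt)=Af_j(x,t)$. Put
\[
G_j=\Big\{x:\sup_{1\le t\le2}\cA f_j(x,t)>\alpha,\ w*f_j(x)\le\vep_1\alpha\Big\}.
\]
On the part of $\{M\chi_F>\alpha\}$ outside $\bigcup_j2^jG_j$, the Hardy--Littlewood maximal function of $\chi_F$ is $\gtrsim\alpha$. So this part has measure $O(\alpha^{-d}|F|)$.

By lower semicontinuity, there is a rational-valued Borel function $\mathbf t$ such that $\cA f_j(x,\mathbf t(x))>\alpha$ on $G_j$. We apply \eqref{diag} to $f_j$ and the measure associated with $\mathbf t$. After rescaling this gives
\[
|2^jG_j|\lesssim\sum_{\lambda\ge\alpha}\lambda^{-d}\sum_KK_1^{-1}D^{-1/8}\int_{|\xi|\approx2^{-j}R}|\widehat{\chi_F}|^2\,d\xi.
\]
Summing over $j$, then over $K$, and then over $\lambda$, we obtain \eqref{rwt}. As $L^{d,\infty}$ is normable, $M$ maps $L^{d,1}$ to $L^{d,\infty}$. \qed

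\begin{rmk}
For fixed $K$ we have $\sum_\lambda D^{-1/8}\lesssim1$. So the first inequality in \eqref{diag} and the second in \eqref{energy} give $\sum_\lambda\lambda^d\mu(X_\lambda)\lesssim|F|$. Thus $\overline M$, unlike $M$, maps $L^{d,1}$ to $L^d$.
\end{rmk}

\subsubsection*{Level sets at $P_3$}
For the rest of this subsection let $p=(3d-1)/2$ and $q=dp/(d-1)$, and put
\[
\fm_\lambda=\lambda^{-q}|F|^{q/p}.
\]
By a \emph{box of shape $K$} we mean a translate $T$ of one of the boxes $T_\tau$ associated with $K$. We then write $\fc(T)=\fc_K$.

\begin{lem}\label{structure}
There are numbers $e_\lambda\ge0$ with $\sum_\lambda e_\lambda\lesssim1$ such that $\mu(X_\lambda)\lesssim e_\lambda\fm_\lambda$. Moreover, for every $L\ge1$, the set $X_\lambda$ is covered by a set of $\mu$-measure $O(L^{-\theta}e_\lambda\fm_\lambda)$ together with boxes $T$, of shapes satisfying $[\lambda K_d]\le L$, such that
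\[
\sum_T\fc(T)^{1/2}\lesssim L^Ce_\lambda\fm_\lambda^{1/2}.
\]
\end{lem}

\begin{proof}
We set
\[
\Lambda=\lambda^{-1}|F|\prod_{k=2}^dK_k^{v_k-1},\qquad D=K_3\cdots K_{d-1}[\lambda K_d][\Lambda].
\]
Summing first over $K_2$, we see that \eqref{Dsum} holds. Let $r_k^*=k+(v_k-1)/(d-1)$. From $v_k=dk-k(k-1)/2$ we get
\[
r_2^*=4,\quad r_{k+1}^*\ge r_k^*+1,\quad r_d^*=q-\frac1{d-1},\quad r_k^*\le2k\le q_k-1\ \ (k\ge3).
\]
So we may take $r_2=4$, $r_k=r_k^*+1/2$ for $3\le k<d$, and $r_d=r_d^*\pm1/4$, with the plus sign exactly when $\lambda K_d\ge1$. Since $E_{K,\nu}\lesssim|F|$, we have
\[
\fN\lesssim K_1^{d+1}\Lambda\lambda K_3\cdots K_d\le K_1^{d+1}D.
\]
Also,
\[
\lambda^{-r_d^*}\prod_{k=2}^dK_k^{k-r_k^*}=\Lambda^{-\frac1{d-1}}\fm_\lambda/|F|.
\]
Therefore the second assertion of Proposition \ref{chain} gives
\[
S\lesssim K_1^2D^\vep\big(K_3\cdots K_{d-1}[\lambda K_d]\big)^{-1/4}\Lambda^{-\frac1{d-1}}\fm_\lambda E_{K,\nu}/|F|.
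\]

By Lemma \ref{decomp}, $|g_{K,\nu}|\lesssim\sigma V|F|\approx K_1^d\Lambda\lambda$ for $t\in[1,2]$. So $X_{\lambda,K,\nu}$ is empty unless $\Lambda\gtrsim\eta K_1^{-d}$, in which case $\Lambda^{-1}\lesssim\eta^{-2}K_1^{2d}[\Lambda]^{-1}$. We take $\vep$ and $\kappa$ small. Then, for the nonempty sets $X_{\lambda,K,\nu}$,
\begin{equation}\label{Sbound}
\eta^{-C}S\lesssim K_1^CD^{-1/(8d)}\fm_\lambda E_{K,\nu}/|F|.
\end{equation}
The powers of $K_1$ in this proof depend only on $d$, and we choose $N$ larger than all of them. Put
\[
e_\lambda=|F|^{-1}\sum_{K,\nu}K_1^ND^{-1/(16d)}E_{K,\nu}.
\]
Since $D\ge[\lambda K_d]$, \eqref{energy} gives $\sum_\lambda e_\lambda\lesssim1$. Proposition \ref{level} and \eqref{Sbound} give $\mu(X_\lambda)\lesssim e_\lambda\fm_\lambda$.

The sets $X_{\lambda,K,\nu}$ with $D>L$ have total measure $O(L^{-1/(16d)}e_\lambda\fm_\lambda)$. To the others we apply the second assertion of Proposition \ref{level}. Their exceptional sets have total measure $O(L^{-\theta}e_\lambda\fm_\lambda)$. To estimate the sum over the boxes, we express $|F|$ through $\Lambda$ and find
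\[
\fm_\lambda\le(\lambda K_d)^{-3d/2}\Lambda^{\frac d{d-1}}K_2^{-2d}K_d^{-d(d-1)/2}\le(K_1D)^C\fc_K.
\]
Hence the boxes which come from $(K,\nu)$ contribute at most a constant times
\[
L^CS\fc_K^{-1/2}\lesssim(K_1L)^CS\fm_\lambda^{-1/2}.
\]
We sum over $K$ and $\nu$ using \eqref{Sbound}.
\end{proof}

\subsubsection*{The strong type estimate at $P_3$}
Let $u_F=\sum_\lambda\fm_\lambda^{-1/q}\chi_{X_\lambda}$. The definition of $X_\lambda$ gives
\begin{equation}\label{pointwise}
\cA\chi_F\lesssim w*\chi_F+|F|^{1/p}u_F,
\end{equation}
and $\int u_F^q\,d\mu\lesssim1$ by Lemma \ref{structure}. We next show that sets of very different sizes interact weakly.

\begin{lem}\label{bilinear}
Let $F$ and $F'$ have finite positive measure, and let $\Delta=[\,|F|/|F'|\,]$. Then $\int(u_Fu_{F'})^{q/2}\,d\mu\lesssim\Delta^{-\theta}$.
\end{lem}

\begin{proof}
A box $T$ of shape $K$ has semi-axes comparable to $b_j=R^{-1}K_d^{d-j}$, $0\le j\le d$. Here $b_0\cdots b_{d-1}=\fc(T)$ and $b_0/b_1=K_d$. If $T'$ has shape $K'$, then $T\cap T'$ lies in a convex body with semi-axes $O(\min(b_j,b_j'))$. So \eqref{convex} gives
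\begin{equation}\label{two}
\mu(T\cap T')\lesssim\prod_{j=0}^{d-1}(b_jb_j')^{1/2}[b_j/b_j']^{-1/2}\le\big(\fc(T)\fc(T')\big)^{1/2}[K_d/K_d']^{-1/2}.
\end{equation}

We use primes for the objects associated with $F'$. The integral equals
\[
\sum_{\lambda,\lambda'}\mu(X_\lambda\cap X'_{\lambda'})(\fm_\lambda\fm'_{\lambda'})^{-1/2}.
\]
Let $L\ge1$, and let $\theta\le1$ be as in Lemma \ref{structure}. Each term is at most a constant times $(e_\lambda+e'_{\lambda'})[\fm_\lambda/\fm'_{\lambda'}]^{-1/2}$. So the terms with $[\fm_\lambda/\fm'_{\lambda'}]\ge L^\theta$ contribute $O(L^{-\theta/2})$.

For the other terms, $[\lambda/\lambda']\ge\Delta^{1/p}L^{-1}$. Hence the boxes given by Lemma \ref{structure} satisfy $[K_d/K_d']\ge\Delta^{1/p}L^{-3}$. By that lemma and \eqref{two}, each such term is at most a constant times
\[
(e_\lambda+e'_{\lambda'})\big(L^{-\theta/2}+L^C\Delta^{-1/(2p)}\big).
\]
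Each $\lambda$ and each $\lambda'$ occurs in $O(1+\log L)$ of these terms. Taking $L$ to be a small power of $\Delta$ completes the proof.
\end{proof}

Now let $0\le f\in L^p$, and let $h_i=f^*(2^i)$, $i\in\Z$, where $f^*$ is the decreasing rearrangement of $f$. There are disjoint sets $F_i$ with $|F_i|=2^i$ such that $f\le\widetilde f:=\sum_ih_i\chi_{F_i}$ almost everywhere. With $a_i=2^{i/p}h_i$, we have $\sum_ia_i^p=\|\widetilde f\|_p^p\lesssim\|f\|_p^p$. By \eqref{pointwise},
\[
\cA f\lesssim w*\widetilde f+\sum_ia_iu_{F_i}.
\]
The function $w*\widetilde f$ is essentially constant on unit balls. So its $L^q(\mu)$ norm is $O(\|w*\widetilde f\|_q)$, which is $O(\|f\|_p)$.

For the second term fix an integer $m\ge q$. H\"older's inequality and Lemma \ref{bilinear}, applied to the largest and the smallest index, give
\begin{align*}
\int\Big(\sum_ia_iu_{F_i}\Big)^qd\mu
&\le\sum_{i_1,\dots,i_m}\int\prod_{l=1}^m(a_{i_l}u_{F_{i_l}})^{q/m}\,d\mu\\
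&\lesssim\sum_{i_1,\dots,i_m}2^{-\theta(\max_li_l-\min_li_l)}\sum_{l=1}^ma_{i_l}^q\lesssim\sum_ia_i^q.
\end{align*}
Since $q\ge p$, we conclude that $\|\cA f\|_{L^q(\mu)}\lesssim\|f\|_p$ for every $d$-dimensional $\mu$. Linearizing the supremum in $t$, we obtain $\|\overline Mf\|_q\lesssim\|f\|_p$.

Thus $\overline M$ is of strong type at $P_1$ and $P_3$. It is of restricted weak type at $P_2$ by \eqref{rwt}. The Marcinkiewicz interpolation theorem now gives the strong type on $\mathcal T\setminus\{P_2\}$. \qed

\subsection{Necessity}\label{sec:nec}
We return to the original $\gamma$ and $\psi$. The examples below are of the familiar Stein and Knapp types; compare \cite{St,KLO,BDH}.

There is an $s_\circ$ with $\psi(s_\circ)>0$ such that $\gamma(s_\circ)$ is not in the span of $\gamma'(s_\circ),\dots,\gamma^{(d-1)}(s_\circ)$. Otherwise, on some interval the unit normal $\xi(s)$ to this span would satisfy $\xi\cdot\gamma^{(j)}=0$ for $0\le j<d$. Differentiation then gives $\xi^{(i)}\cdot\gamma^{(j)}=0$ for $i+j<d$, and $\xi^{(i)}\cdot\gamma^{(d-i)}\ne0$. So $\xi,\dots,\xi^{(d-1)}$ would be independent and orthogonal to $\gamma$. This forces $\gamma=0$ on the interval, contradicting \eqref{nonv}.

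We choose linear coordinates $x=(x',x_d)$ such that $\gamma^{(j)}(s_\circ)=e_j$. Then $\beta:=\gamma_d(s_\circ)\ne0$, and near $s_\circ$ we have
\[
|\gamma_j(s)-\gamma_j(s_\circ)|\approx|s-s_\circ|^j,\quad1\le j\le d.
\]
In particular, $|x_d-t\gamma_d(s)|\approx t|s-s_\circ|^d$ when $t=x_d/\beta>0$. Below, $C_0$ is a large constant and $\delta\to0$.

Let $f(x)=|x_d|^{-1/d}(\log(1/|x_d|))^{-1}$ for $|x'|\le C_0$ and $0<|x_d|\le1/2$, and let $f=0$ elsewhere. Then $f\in L^{d,a}$ for every $a>1$. However, $Af(x,x_d/\beta)=\infty$ whenever $|x'|\le1$ and $x_d/\beta\in[1,2]$. So $a=1$ is necessary in Theorem \ref{max}, and $\overline M$ is unbounded at $P_2$.

Next, let $F=\{|x'|\le C_0,\ |x_d|\le\delta\}$. If $|x'|\le1$ and $t=x_d/\beta\in[\delta,1]$, then $A\chi_F(x,t)\gtrsim(\delta/t)^{1/d}$. Hence
\[
\|M\chi_F\|_{L^{d,b}}\gtrsim|F|^{1/d}(\log(1/\delta))^{1/b},
\]
and $b=\infty$ is necessary. This completes the proof of Theorem \ref{max}.

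Finally, suppose that $\overline M$ is bounded from $L^p$ to $L^q$. Translation invariance gives $q\ge p$. If $F$ is the $\delta$-neighborhood of $-\gamma([-1,1])$, then $A\chi_F(x,1)\gtrsim1$ for $|x|<\delta$. This gives
\[
\frac dq\ge\frac{d-1}p.
\]
Let $Q=\{x:|x_j|\le\delta^j,\ 1\le j\le d\}$ and $F=C_0Q$. Then $\overline M\chi_F\gtrsim\delta$ on $\bigcup_{1\le t\le2}(t\gamma(s_\circ)+Q)$. Since $\beta\ne0$, this set has measure $\gtrsim\delta^{d(d-1)/2}$. Therefore
\[
1+\frac{d(d-1)}{2q}\ge\frac{d(d+1)}{2p}.
\]
These three conditions define $\mathcal T$, and Theorem \ref{improving} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BDH} D. Beltran, J. Duncan, and J. Hickman, \emph{Off-diagonal estimates for the helical maximal function}, arXiv:2305.17133.

\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman, and A. Seeger, \emph{Sharp $L^p$ bounds for the helical maximal function}, Amer. J. Math. \textbf{147} (2025).

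\bibitem{BH} D. Beltran and J. Hickman, \emph{A counterexample for local smoothing for averages over curves}, arXiv:2505.07788.

\bibitem{B1} J. Bourgain, \emph{Estimations de certaines fonctions maximales}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{301} (1985), 499--502.

\bibitem{B2} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. \textbf{47} (1986), 69--85.

\bibitem{BDG} J. Bourgain, C. Demeter, and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. \textbf{184} (2016), 633--682.

\bibitem{CLPY} A. Carbery, Z. K. Li, Y. Pang, and P.-L. Yung, \emph{A weighted formulation of refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve}, arXiv:2510.04345.

\bibitem{C} M. Christ, \emph{Quasiextremals for a Radon-like transform}, arXiv:1106.0722.

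\bibitem{GMO} S. Gan, D. Maldague, and C. Oh, \emph{Sharp local smoothing estimates for curve averages}, arXiv:2507.09696.

\bibitem{GOS} S. Gan, C. Oh, and J. Shin, \emph{Sharp helical maximal estimates in all dimensions}, arXiv:2610.37250.

\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung, and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. \textbf{143} (2021), 1983--1998.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou, and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{KLO} H. Ko, S. Lee, and S. Oh, \emph{Maximal estimates for averages over space curves}, Invent. Math. \textbf{228} (2022), 991--1035.

\bibitem{KLO2} H. Ko, S. Lee, and S. Oh, \emph{Sharp smoothing properties of averages over curves}, Forum Math. Pi \textbf{11} (2023), e4.

\bibitem{L} S. Lee, \emph{Endpoint estimates for the circular maximal function}, Proc. Amer. Math. Soc. \textbf{131} (2003), 1433--1442.

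\bibitem{LZ} S. Lee and S. Zhao, \emph{The strong type endpoint estimate for the local spherical maximal function}, arXiv:2610.27803.

\bibitem{OW} C. Oh and J. Woo, \emph{Improved $L^p$ bounds for the helical maximal function in dimensions $n\ge5$}, arXiv:2609.17466.

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.

\bibitem{Sch} W. Schlag, \emph{A generalization of Bourgain's circular maximal theorem}, J. Amer. Math. Soc. \textbf{10} (1997), 103--122.

\bibitem{SS} W. Schlag and C. D. Sogge, \emph{Local smoothing estimates related to the circular maximal theorem}, Math. Res. Lett. \textbf{4} (1997), 1--15.

\bibitem{STW} A. Seeger, T. Tao, and J. Wright, \emph{Endpoint mapping properties of spherical maximal operators}, J. Inst. Math. Jussieu \textbf{2} (2003), 109--144.

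\bibitem{St} E. M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. \textbf{73} (1976), 2174--2175.

\bibitem{T} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. \textbf{96} (1999), 363--375.

\end{thebibliography}

\end{document}
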